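# The smallest actions of the automorphism group of a free group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge5$, the smallest set on which $\mathrm{SAut}(F_n)$ or $\mathrm{SOut}(F_n)$ acts non-trivially has $2^n-1$ points. This answers a question of Baumeister, Kielak and Pierro. We also classify the maximal subgroups of index at most $2^{cn^2}$, for an absolute constant $c>0$. They form three explicit families, and all are congruence subgroups.

## 1. Introduction

Let $F=F_n$ be the free group of rank $n$ and $H=\mathbb Z^n$ its abelianization. Let $G_n=\mathrm{SAut}(F_n)$ be the preimage of $\mathrm{SL}(H)$ in $\mathrm{Aut}(F)$.

**Previous results.** Baumeister, Kielak and Pierro [BKP] proved that the smallest non-trivial quotient of $G_n$, $n\geq 3$, is $\mathrm{SL}_n(\mathbb F_2)$. Kolay [K2] reproved this with the inductive orbit–stabilizer method of [K1]. These results concern normal subgroups.

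The least index of an arbitrary proper subgroup of $G_n$ or $\mathrm{SOut}(F_n)$ is left as an open question in [BKP]. For mapping class groups the answer is known [BGP]. The best general lower bound I know for $G_n$ is that of [BKP]: for $n\ge7$ the index is at least
$$\max_{r\le n/2-3}\ \min\Big\{2^{\,n-r-\epsilon},\binom nr\Big\},$$
where $\epsilon=0$ for odd $n$ and $\epsilon=1$ for even $n$. This quantity is at most $2^{0.78n}$. Spector [Sp] improved the bounds for some small $n$ by computer.

**New results.** The first theorem answers the question.

**Theorem A.** *For $n\ge4$, every action of $G_n$ on fewer than $2^n$ points factors through $\mathrm{SL}_n(\mathbb F_2)$. For $n\ge5$, the smallest non-trivial actions of $\mathrm{SAut}(F_n)$ and of $\mathrm{SOut}(F_n)$ have $2^n-1$ points. There are exactly two: on the non-zero vectors of $\mathbb F_2^n$, and on those of its dual.*

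Section 2 recalls a surjection $\Psi:G_n\to H\rtimes \mathrm{SL}(H)$. It gives a transitive *affine action* of $G_n$ on $H/pH$ for each prime $p$. The case $p=2$ shows that the bound $2^n$ in Theorem A is sharp.

The second theorem finds all primitive actions in a much larger range.

**Theorem B.** *Let $n\ge4$. The following subgroups of $G_n$ are maximal:*

1. *the stabilizer of a non-zero proper subspace of $H/pH$, for a prime $p$;*
2. *the stabilizer of a point in the affine action on $H/pH$, for a prime $p$;*
3. *the stabilizer of a normal subgroup $N\lhd F$ with $F/N\cong S^r$, where $S$ is a finite non-abelian simple group, $r\ge1$ and $|S|^r<2^{n/4}$.*

*There is an absolute constant $c>0$ such that every maximal subgroup of index at most $2^{cn^2}$ is on this list.*

The proof gives $c=10^{-5}$. I have not optimized this value, so the classification has content only for large $n$. The exponent $n^2$ is optimal (Section 7). The classification of finite simple groups is not used.

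**Corollary.** *Consider indices and degrees at most $2^{cn^2}$.*

- *Every maximal subgroup of $G_n$ is a congruence subgroup: it contains the kernel of the action on some finite characteristic quotient of $F$.*
- *The maximal subgroups of $\mathrm{SOut}(F_n)$ are given by the same list, with type 2 occurring only for $p\mid n-1$.*
- *Every action of $G_n$ whose image is a full alternating group of degree at least $5$ is one of the actions studied by Gilman [Gi], on $\{N\lhd F:F/N\cong S\}$ with $S$ non-abelian simple.*

**Method.** Kolay's method has two steps. First one exhibits many elements whose images must be distinct, because any coincidence forces a collapse. Then one finds a group of smaller rank in a stabilizer and inducts. Theorem A applies both steps to the orbits of a free subgroup of Nielsen moves. For Theorem B we apply the first step to a direct product of linearly many free groups of linear rank. This is the source of the exponent $n^2$.

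## 2. Slides and the affine quotient

Write $[g,h]=ghg^{-1}h^{-1}$, and $A'$ for the commutator subgroup of $A$. The *core* of a subgroup is the intersection of its conjugates.

Given a basis $x_1,\dots,x_n$ of $F$, put $F_I=\langle x_i:i\in I\rangle$. Let $F^i$ be generated by all letters except $x_i$, and $F^{ij}$ by all except $x_i,x_j$. Let $e_i\in H$ be the class of $x_i$.

For $w\in F^i$, the *slide* $\rho_i(w)$ sends $x_i$ to $x_iw$ and fixes $F^i$. The map $\rho_i$ is an injective homomorphism. If an automorphism $\alpha$ fixes $x_i$ and preserves $F^i$, then
$$\alpha\rho_i(w)\alpha^{-1}=\rho_i(\alpha(w)).\tag{1}$$
The group $G_n$ is generated by the moves $x_i\mapsto x_ix_j$ and $x_i\mapsto x_jx_i$. It is perfect for $n\ge3$ (see [BKP, §2]).

**Lemma 2.1.** *Let $\phi$ be a homomorphism from a finitely generated free group to a group of order at most $2^t$. Every basis has a subset $T$, with $|T|\le t$, whose image generates $\operatorname{im}\phi$. Multiplying the other letters on the left by suitable elements of $\langle T\rangle$ puts them in $\ker\phi$.*

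*Proof.* Choose $T$ greedily. Each new letter at least doubles the image. ∎

Let $J(\alpha)=(\partial\alpha(x_i)/\partial x_j)$ be the matrix of Fox derivatives, with entries projected to $\mathbb Z[H]$. The chain rule gives $J(\alpha\beta)=\alpha_*(J(\beta))J(\alpha)$. Thus $\det J(\alpha)$ is a unit, so up to sign it is a group element $\delta(\alpha)\in H$. This is Morita's crossed homomorphism (see [Sa]). It defines a homomorphism
$$\Psi:\mathrm{Aut}(F)\to H\rtimes\mathrm{GL}(H),\qquad \alpha\mapsto(\delta(\alpha),\alpha_*).$$
For $n\ge3$, let $\Theta_n$ be the normal closure of $\rho_1([x_2,x_3])$ in $\mathrm{Aut}(F)$.

**Lemma 2.2.** *For $n\ge4$, $\Psi$ induces an isomorphism $G_n/\Theta_n\cong H\rtimes\mathrm{SL}(H)$.*

*Proof.* Let $\kappa_{ij}$ send $x_i$ to $x_jx_ix_j^{-1}$ and fix the other letters. Directly from the definition, $\Psi$ kills $\Theta_n$ and sends $\kappa_{ij}$ to translation by $e_j$. This gives surjectivity.

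By Magnus [Ma], the kernel $\mathrm{IA}_n$ of the action on $H$ is generated by the $\kappa_{ij}$ and the $\rho_i([x_j,x_l])$. We claim that $\kappa_{ij}$ is independent of $i$ modulo $\Theta_n$. Granting this, $\mathrm{IA}_n/\Theta_n$ has $n$ generators. They commute, since $\kappa_{ij}$ and $\kappa_{hl}$ commute when the four indices are distinct. They map to a basis of $H$, so injectivity follows.

To prove the claim, let $(u,v)$ be a basis of $\langle x_1,x_2\rangle$. Let $\kappa(u,v)$ send $u$ to $x_3ux_3^{-1}$ and fix $v,x_3,\dots,x_n$. The automorphisms $\kappa(u,v)^{-1}\kappa(uv,v)$ and $\kappa(u,v)^{-1}\kappa(vu,v)$ send $u$ to $u[x_3,v]$ and $[v^{-1},x_3]u$ respectively. Both lie in $\Theta_n$. So, modulo $\Theta_n$,
$$\kappa(uv,v)\equiv\kappa(vu,v)\equiv\kappa(u,v)=\kappa(u^{-1},v).$$
With $w=x_1x_2$, this gives $\kappa(x_1,w)\equiv\kappa(x_2,w)$. The product $\kappa(u,v)\kappa(v,u)$ does not depend on $(u,v)$, so $\kappa(w,x_1)\equiv\kappa(w,x_2)$. Hence $\kappa_{23}\equiv\kappa(w,x_1)\equiv\kappa(w,x_2)\equiv\kappa_{13}$. ∎

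## 3. Proof of Theorem A

We prove two statements by simultaneous induction.

- $(\mathrm P_n)$, for $n\ge3$: $\Theta_n$ acts trivially on every $G_n$-set with fewer than $2^n$ points.
- $(\mathrm Q_n)$, for $n\ge2$: every proper subgroup of $G_n$ has index at least $2^{n-1}$.

Statement $(\mathrm Q_2)$ is trivial, and $(\mathrm Q_3)$ holds because $G_3$ is perfect.

### For $n\ge4$, $(\mathrm P_n)$ implies Theorem A and $(\mathrm Q_n)$

For $m\ge2$, the group $\mathrm{SL}_m(\mathbb Z)$ is transitive on the characters of $\mathbb Z^m$ of a given finite order $d$. There are $2^m-1$ of these if $d=2$, and at least $3^m-1$ if $d\ge3$.

Let $G_n$ act on $\Omega$ with $|\Omega|<2^n$. By Lemma 2.2, the action factors through $H\rtimes\mathrm{SL}(H)$. The characters of $H$ occurring in $\mathbb C^\Omega$ form an invariant set that contains the trivial character. A non-trivial character would therefore force $|\Omega|\ge2^n$. So the action factors through $\mathrm{SL}_n(\mathbb Z)$.

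Now apply the same count to $\mathbb Z^{n-1}\rtimes\mathrm{SL}_{n-1}(\mathbb Z)\le \mathrm{SL}_n(\mathbb Z)$. Since $3^{n-1}-1\ge2^n$, the squares of elementary matrices act trivially. They normally generate the level $2$ congruence subgroup [Me]. So the action factors through $\mathrm{SL}_n(\mathbb F_2)$.

The least index of a proper subgroup of $\mathrm{SL}_n(\mathbb F_2)$ is $8$ for $n=4$ and $2^n-1$ for $n\ge5$ [KL, Theorem 5.2.2]. This gives $(\mathrm Q_n)$. A subgroup of index $2^n-1$ contains a Sylow $2$-subgroup, which is a Borel subgroup. It is therefore parabolic, and its index forces it to be a point or hyperplane stabilizer. Both actions descend to $\mathrm{SOut}(F_n)$.

### Proof of $(\mathrm P_n)$

Put $m=n-1$. Assume $(\mathrm Q_m)$, and also $(\mathrm P_m)$ if $m\ge3$. Let $G_n$ act on $\Omega$ with $|\Omega|<2^{m+1}$.

Let $R=\rho_n(F_m)$, and let $L$ be the group of moves $x_n\mapsto wx_n$ with $w\in F_m$. These groups commute, and they are conjugate in $G_n$ by the map inverting $x_1$ and $x_n$. The inversion of $x_1$ normalizes $R$, so every $\mathrm{Aut}(F)$-conjugate of $R$ is a $G_n$-conjugate. It therefore suffices to prove that $R$ acts through an abelian group.

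Suppose instead that $R$ induces a non-abelian group $Q=F_m/M$ on one of its orbits $O$. By (1), $G_m$ permutes the $R$-orbits, and the kernel attached to $\alpha O$ is $\alpha(M)$.

*Step 1: $|O|\ge4$.* Otherwise $|O|=3$ and $Q\cong S_3$, so $M$ lies in a unique subgroup of index two. The group $G_m$ is transitive on the $2^m-1$ such subgroups. Hence $|\Omega|\ge3(2^m-1)\ge2^{m+1}$, a contradiction.

*Step 2: $G_m$ preserves $O$ and $M$.* Otherwise $(\mathrm Q_m)$ gives $|\Omega|\ge4\cdot2^{m-1}$. Since $M$ is invariant and $Q$ is non-abelian, $M$ contains no member of a basis of $F_m$, and no commutator of two distinct members of a basis.

*Step 3: $|O|\ge2^m$.* For $m=2$ this is Step 1. For $m\ge3$, the element $\rho_1([x_2,x_3])\in\Theta_m$ conjugates $\rho_n(x_1)$ to $\rho_n(x_1[x_2,x_3])$. These two act differently on $O$. So $\Theta_m$ acts non-trivially on $O$, and $(\mathrm P_m)$ applies.

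*Step 4: $|O|=|Q|$.* By Step 3, any two subsets of $\Omega$ of size $|O|$ meet. As $L$ permutes the $R$-orbits, it preserves $O$. Being conjugate to $R$, it has an orbit of size $|O|$. That orbit meets $O$ and so equals $O$. Two commuting transitive permutation groups are both regular, so $|O|=|Q|$.

*Step 5: $|Q|\ge2^{m+1}$.* This refines the count in [K2]. Let $Q_j$ be the image of $\langle x_1,\dots,x_j\rangle$. The group $Q_2$ is non-abelian by Step 2. It is not $S_3$, since $F_2$ has no $G_2$-invariant subgroup of index two. Thus $|Q_2|\ge8$. If $Q_{j+1}=Q_j$, then $M$ contains $x_{j+1}w$ for some $w\in\langle x_1,\dots,x_j\rangle$, contrary to Step 2. So $|Q|\ge8\cdot2^{m-2}$.

Steps 4 and 5 contradict $|\Omega|<2^{m+1}$. ∎

## 4. A structure theorem and three counting lemmas

In Sections 4–6 we fix an integer $k\ge1$ and assume
$$s=60k,\qquad D=2^{ks},\qquad n\ge18s,\qquad \Gamma\le\mathrm{Aut}(F),\qquad[\mathrm{Aut}(F):\Gamma]\le D.$$
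Note that $D^{2/s}=4^k$. Given a basis of $F$, put
$$K_i=\{w\in F^i:\rho_i(w)\in\Gamma\}.$$
Theorem B will follow from the next result, in which $\Gamma$ need not be maximal.

**Theorem C.** *There is a $\Gamma$-invariant normal subgroup $N\lhd F$ of index at most $4^k$ such that:*

*(a) in a suitable basis, $K_i=N\cap F^i$ for all but at most $5s+16k$ indices $i$;*

*(b) if $N=F$, then $\Theta_n\le\Gamma$.*

Call a family of finite-index subgroups of a free group $A$ *stable* if a single subgroup of index at most $D$ in $\mathrm{Aut}(A)$ preserves each member. Intersecting a stable family with a free factor gives a stable family in that factor.

If $A=F_I$, embed $\mathrm{Aut}(A)$ in $\mathrm{Aut}(F)$ by fixing the other letters. Then $\Gamma_A=\Gamma\cap\mathrm{Aut}(A)$ has index at most $D$ in $\mathrm{Aut}(A)$. In particular, $K_i$ is stable in $F^i$, by (1).

We will use the following observation twice.

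**(R)** *Suppose $A=BK$ for subgroups $B,K$, and $\alpha\in\mathrm{Aut}(A)$ fixes $B$ pointwise and preserves $K$. Then $\alpha(g)\equiv g$ modulo the core of $K$, for all $g\in A$.*

Indeed, $\alpha$ fixes every left coset of $K$. So $\alpha(g)bK=\alpha(gbK)=gbK$ for all $b\in B$.

**Lemma 4.1.** *Let $A$ be free of finite rank $a\ge s$. Let $(P_l)$ be a stable family with $\sum_l[A:P_l]\le2^{10k}$. Then the intersection $M$ of the cores of the $P_l$ has index at most $4^k$.*

*Proof.* We first find a basis $z_1,\dots,z_a$ whose first $25k$ letters generate a group transitive on each $A/P_l$. The argument uses random subproducts, as in [BCFLS].

Suppose $z_1,\dots,z_j$ have been chosen. Call an orbit of $\langle z_1,\dots,z_j\rangle$ on $\bigsqcup_l A/P_l$ *bad* if it is not an $A$-orbit. Consider the words
$$z_{j+1}^{\epsilon_{j+1}}\cdots z_a^{\epsilon_a},\qquad\epsilon_i\in\{0,1\}.$$
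Given a bad orbit, let $z_i$ be the last letter that does not preserve it. Of two words differing only in $\epsilon_i$, at most one preserves it. So, if there are bad orbits, some non-empty word $w$ fails to preserve at least half of them.

Replace one of the letters occurring in $w$ by $w$, and renumber so that $z_{j+1}=w$. Each orbit not preserved by $w$ merges with another such orbit. The number of bad orbits thus drops to at most $3/4$ of its previous value. Since $(3/4)^{25k}2^{10k}<1$, none remain after $25k$ steps.

Order the remaining letters so that the image of $\langle z_1,\dots,z_j\rangle$ in $A/M$ grows strictly until it is all of $A/M$. Put $B=\langle z_1,\dots,z_{28k}\rangle$. Its image is either $A/M$ or has order at least $2^{3k}$.

The automorphisms $z_i\mapsto z_iu_i$, for $i>28k$ and $u_i\in B$, form a group $B^{a-28k}$. By (R), such an automorphism can preserve every $P_l$ only if every $u_i$ lies in $M$. Stability gives
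$$[B:B\cap M]^{a-28k}\le D.$$
As $a-28k\ge s/2$, the image of $B$ has order at most $4^k$. It is therefore all of $A/M$. ∎

**Lemma 4.2.** *Let $A$ be free of finite rank at least $2s$. If a stable subgroup $K$ contains $s$ members of a basis of $A$, then its core has index at most $4^k$.*

*Proof.* Write the basis as $Y\sqcup Z$, with $Y\subset K$ and $|Y|=s$. For $T\subset Y$ with $|T|\le s/2$, put $A_T=\langle Z\cup T\rangle$. Let $Q_T$ be the permutation group induced by $A_T$ on its orbit through the point $\omega=K$ of $A/K$.

Consider the automorphisms $y\mapsto yu_y$, for $y\in Y\setminus T$ and $u_y\in A_T$. Such an automorphism can preserve $K$ only if all $u_y$ lie in $K$. Hence $[A_T:K\cap A_T]\le D^{2/s}=4^k$. Lemma 4.1 now gives $|Q_T|\le4^k$.

Among these sets $T$, choose one of greatest size with $|Q_T|\ge2^{|T|}$. The empty set qualifies. Then $|T|\le2k<s/2$. For every $y\in Y\setminus T$, maximality gives $|Q_{T\cup\{y\}}|<2|Q_T|$. The image of $A_T$ in $Q_{T\cup\{y\}}$ surjects onto $Q_T$, so it is all of $Q_{T\cup\{y\}}$.

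Thus $A_T\omega$ is invariant under every letter, and equals $A/K$. So $[A:K]\le4^k$, and Lemma 4.1 finishes the proof. ∎

Let $U$ have finite index in a product $A_1\times\dots\times A_s$. Let $P_j^+(U)$ be the group of $j$th coordinates of those elements of $U$ whose coordinates before $j$ are trivial. Define $P_j^-(U)$ in the same way, with the coordinates after $j$ trivial. Filtering one coordinate at a time gives, for either sign,
$$\prod_j[A_j:P_j^\pm(U)]=[A_1\times\dots\times A_s:U].\tag{2}$$

**Lemma 4.3.** *Fix a basis of $F$ and disjoint index sets $I,J$ with $|I|\ge s$ and $|J|=s$. There is $M\lhd F_I$ of index at most $4^k$ such that $M'\le K_j$ for at least $s/2$ indices $j\in J$.*

*Proof.* Put $A=F_I$. The groups $\rho_j(A)$, $j\in J$, generate a direct product $A^J$. Put $U=\Gamma\cap A^J$ and $P_j=P_j^+(U)\cap P_j^-(U)$.

The commutator of an element trivial before $j$ with one trivial after $j$ is supported in coordinate $j$. Hence $P_j'\le K_j$.

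By (2), $\prod_j[A:P_j]\le D^2$, so at least $s/2$ of the $P_j$ have index at most $2^{4k}$. All are preserved by $\Gamma_A$. Since $30k\cdot2^{4k}\le2^{10k}$, Lemma 4.1 applies to $s/2$ of them. ∎

## 5. Finding small slots

A *slot* is a pair $(x,A)$ with $F=\langle x\rangle*A$. A basis has the $n$ slots $(x_i,F^i)$, and $K_i$ depends only on the $i$th slot. Call that slot *small* if the core of $K_i$ in $F^i$ has index at most $4^k$.

**Proposition 5.1.** *Given a basis of $F$ and an index set $E$, one can replace the letters indexed by $E$ with another basis of $F_E$ so that all but at most $5s$ of the slots indexed by $E$ are small.*

*Proof.* It suffices to produce one small slot when $|E|=5s$. We can then repeat on the remaining indices, since a change of basis among the other letters does not alter a slot.

*Step 1: commutators.* Split $E=J_1\sqcup J_2\sqcup Z$ into sets of sizes $s,s,3s$. Lemma 4.3 gives normal subgroups
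$$M_1\lhd F_{J_2\cup Z},\qquad M_2\lhd F_{J_1\cup Z}$$
of index at most $4^k$. It also gives sets $J_\nu^*\subset J_\nu$ of size $s/2$ with $M_\nu'\le K_i$ for $i\in J_\nu^*$.

Apply Lemma 2.1 to $F_{J_1^*}$ modulo $M_2$, to $F_{J_2^*}$ modulo $M_1$, and to $F_Z$ modulo $M_1\cap M_2$. After these changes of basis, there are sets $I_\nu\subset J_\nu^*$ and $Z_0\subset Z$, with $|I_\nu|\ge28k$ and $|Z_0|\ge3s-4k$, such that
$$F_{I_2\cup Z_0}\le M_1,\qquad F_{I_1\cup Z_0}\le M_2.$$
For $i\in I:=I_1\cup I_2$, the changes preserve $F^i$ and multiply $x_i$ on the left by an element of $F^i$. So they do not alter $\rho_i$ or $K_i$. Therefore
$$(F_{I_2\cup Z_0})'\le K_i\quad(i\in I_1),\qquad(F_{I_1\cup Z_0})'\le K_i\quad(i\in I_2).\tag{3}$$

*Step 2: simultaneous slides.* Put $B=F_{Z_0}$, and write $\bar b$ for the class of $b$ in $B/B'$. By (3), the intersection of $\Gamma$ with $\prod_{i\in I}\rho_i(B)$ is the preimage of a lattice
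$$\Lambda\le\mathbb Z^I\otimes B/B'.$$
This lattice has index at most $D$ and is $\Gamma_B$-invariant.

Let $y_1,\dots,y_s$ be $s$ of the letters of $B$, and let $V$ be generated by the others. The slides of the $y_j$ by elements of $V$ form a group $V^s\le\mathrm{Aut}(B)$. Put
$$\Lambda_j=P_j^-\Big(\Lambda\cap\bigoplus_{l=1}^s\mathbb Z^I\otimes\bar y_l\Big)\le\mathbb Z^I,\qquad V_j=P_j^+(\Gamma\cap V^s)\le V.$$
By (2), some $j$ satisfies $[\mathbb Z^I:\Lambda_j]\,[V:V_j]\le D^{2/s}=4^k$. Fix this $j$.

Let $\mu\in\Lambda_j$ and $z\in V_j$. There is $\lambda\in\Lambda$ of the form $\mu\otimes\bar y_j+\sum_{l<j}\mu^{(l)}\otimes\bar y_l$. There is also $\gamma\in\Gamma_B$ that fixes $y_l$ for $l<j$ and sends $y_j$ to $y_jz$. Hence
$$\mu\otimes\bar z=\gamma\lambda-\lambda\in\Lambda.$$

Since $|I_\nu|>2k$, some standard basis vector indexed by $I_\nu$ is congruent modulo $\Lambda_j$ to an integer combination of the others indexed by $I_\nu$. Adding the two resulting relations gives $\mu\in\Lambda_j$ with $\mu_{i_1}=\mu_{i_2}=1$ for some $i_1\in I_1$ and $i_2\in I_2$.

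Put $W=\{z\in V:\mu\otimes\bar z\in\Lambda\}$. It is normal in $V$ and contains $V_j$. By Lemma 2.1, it contains at least $2s-6k\ge s$ members of a basis of $V$. For every $z\in W$,
$$\tau_z=\prod_{i\in I}\rho_i(z^{\mu_i})\in\Gamma.$$

*Step 3: a single slide.* Put $t_i=x_{i_2}$ for $i\in I_1$, and $t_i=x_{i_1}$ for $i\in I_2\setminus\{i_2\}$. Form a new basis by replacing $x_i$ with $x_it_i^{-\mu_i}$ for each $i\in I\setminus\{i_2\}$. For $z\in W$, let $\sigma_z$ be the slide of $x_{i_2}$ by $z$ in this new basis.

In the old basis, $\sigma_z$ agrees with $\tau_z$ on $x_{i_1}$, on $x_{i_2}$, and on all letters outside $I$. For the other $i\in I$ we have $\sigma_z(x_i)=x_it_i^{-\mu_i}(t_iz)^{\mu_i}$. Thus
$$\tau_z^{-1}\sigma_z=\prod_{i\in I\setminus\{i_1,i_2\}}\rho_i(w_i),\qquad w_i=z^{-\mu_i}(t_iz^{-1})^{-\mu_i}t_i^{\mu_i}\in\langle t_i,z\rangle'.$$
By (3), each $w_i$ lies in $K_i$. So $\sigma_z\in\Gamma$.

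In the new basis, therefore, $K_{i_2}$ contains $W$. By Lemma 4.2, this slot is small. ∎

## 6. Proof of Theorem C

Call a basis *rich* if it has at least $s$ small slots. Say that $N\lhd F$ *fits* the $i$th slot if $K_i=N\cap F^i$.

**Lemma 6.1.** *For each rich basis $X$ there is a unique $N(X)\lhd F$ of index at most $4^k$ that fits all but at most $16k$ of its small slots. If two bases share $s$ small slots, they give the same subgroup.*

*Proof.* For each small slot $i$, let $\phi_i:F^i\to Q_i$ be the quotient by the core of $K_i$. By Lemma 2.1, choose an index set $T_i\not\ni i$ of size at most $2k$ with $\phi_i(F_{T_i})=Q_i$.

Call two distinct small slots $i,j$ *compatible* if $j\notin T_i$ and $i\notin T_j$. Suppose they are, and let $u\in K_j\cap F^{ij}$. Then $\rho_j(u)\in\Gamma$ preserves $K_i$, by (1), and fixes $F_{T_i}$ pointwise. By (R), $\phi_i(x_ju)=\phi_i(x_j)$. So $u\in\ker\phi_i$.

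By symmetry, the four groups $K_i$, $\ker\phi_i$, $K_j$, $\ker\phi_j$ have the same intersection with $F^{ij}$. Since $F^{ij}$ maps onto both $Q_i$ and $Q_j$, it follows that $K_i=\ker\phi_i$ and $K_j=\ker\phi_j$. It also follows that there is an isomorphism $\iota_{ij}:Q_j\to Q_i$ with $\iota_{ij}\phi_j=\phi_i$ on $F^{ij}$.

The graph of incompatible pairs has average degree at most $4k$. So at least $s/2=30k$ of its vertices have degree at most $8k$. Choose two compatible ones, numbered $1$ and $2$. Define $\phi:F\to Q_1$ to be $\phi_1$ on $F^1$ and $\iota_{12}\phi_2$ on $F^2$. Its kernel fits slots $1$ and $2$.

Let $j$ be compatible with both. Then $\phi=\iota_{1j}\phi_j$ on $F^{1j}$, and $\phi=\iota_{12}\iota_{2j}\phi_j$ on $F^{2j}$. Both subgroups contain $F_{T_j}$, so the two isomorphisms agree. Together the subgroups generate $F^j$, so $\ker\phi$ fits slot $j$. At most $16k$ small slots have been excluded. This proves existence.

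Now let $N$ and $\widetilde N$ be subgroups as in the statement, for two bases (possibly equal) sharing $s$ small slots. They both fit at least $s-32k>4k$ slots of the first basis. Put $M=N\cap\widetilde N$, which has index at most $2^{4k}$. By Lemma 2.1, one of these slots $i$ satisfies $F=F^iM$. Hence
$$N=(N\cap F^i)M=K_iM=\widetilde N.\qquad∎$$

**Lemma 6.2.** *The subgroup $N(X)$ is the same for all rich bases $X$.*

*Proof.* Let $X$ be any basis and $E$ a set of $6s$ indices. An *$E$-refinement* of $X$ replaces the letters indexed by $E$ with a basis of $F_E$, in such a way that at least $s$ slots indexed by $E$ are small. One exists by Proposition 5.1.

If $E$ and $\widetilde E$ are disjoint, we can perform an $E$-refinement and an $\widetilde E$-refinement simultaneously. The result shares $s$ small slots with each. By Lemma 6.1, the two refinements give the same subgroup.

Since $n\ge18s$, any two sets of size $6s$ are both disjoint from a third. So all refinements of $X$ give one subgroup $N^*(X)$. A rich basis is a refinement of itself, so $N^*(X)=N(X)$ when $X$ is rich.

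An elementary Nielsen move involves at most two indices. If $E$ avoids them, the move commutes with an $E$-refinement and leaves the slots indexed by $E$ unchanged. So it does not change $N^*$. Nielsen moves connect all bases. ∎

Let $N$ be this common subgroup. For $\gamma\in\Gamma$, the groups $K_i$ of the basis $\gamma X$ are the images under $\gamma$ of those of $X$. So $\gamma(N)=N(\gamma X)=N$ for rich $X$, and $N$ is $\Gamma$-invariant. Part (a) of Theorem C follows from Lemma 6.1 and Proposition 5.1 with $E=\{1,\dots,n\}$.

### Proof of part (b)

Suppose $N=F$, and take any basis. We show that $[x_2,x_3]\in K_1$. As the basis is arbitrary, this gives $\Theta_n\le\Gamma$.

Apply Proposition 5.1 to $\{4,\dots,n\}$. This does not change $K_1$. By Lemma 6.1, at least $n-3-5s-16k\ge3s$ of the new letters have *all* their slides in $\Gamma$. Name $3s$ of them $u_l,v_l,y_l$, for $1\le l\le s$. Put
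$$a_l=u_l^{-1}v_l,\qquad B=\langle a_1,\dots,a_s\rangle,\qquad C=\langle x_2,x_3,y_1,\dots,y_s\rangle,$$
and let $K=K_1\cap(B*C)$.

Let $w$ be a word in $C$ and the $a_h$ with $h\ne l$. Sliding $v_l$ by $w$ sends $a_l$ to $a_lw$. Sliding $u_l$ by $w$ sends $a_l$ to $w^{-1}a_l$. These slides preserve $K$, by (1). Hence:

$(*)$ *$K$ is invariant under $\mathrm{SAut}(B)$ and under all substitutions $a_l\mapsto ga_lh$ with $g,h\in C$.*

Form a second basis by replacing each $v_l$ with $a_l$, and $x_1$ with $x_1(y_1\cdots y_s)^{-1}$. For $w\in B$, the slide of $y_j$ by $w$ in the second basis is the product of two slides in the first basis. One is the slide of $y_j$ by $w$, which lies in $\Gamma$. The other is $\rho_1(t^{-1}wt)$, where $t=y_{j+1}\cdots y_s$.

Apply Lemma 4.3 in the second basis, to the factor $B$ and the letters $y_j$. We obtain an index $j$ and $M\lhd B$ of index at most $4^k$ with $t^{-1}M't\le K$. The substitution $a_l\mapsto ta_lt^{-1}$, for all $l$, then gives $M'\le K$.

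By Lemma 2.1, $M$ contains two members of a basis of $B$. So $(*)$ gives $[a_1,a_2]\in K$. For $g\in C$ we have
$$[ga_1,a_2]=[ga_1g^{-1},ga_2g^{-1}]\,[g,a_2].$$
By $(*)$, it follows that $[g,a_2]\in K$ for all $g\in C$. For $g,h\in C$ we also have
$$[g,ha_2]=[g,h]\,[hgh^{-1},ha_2h^{-1}].$$
By $(*)$ again, $[g,h]\in K$. In particular $[x_2,x_3]\in K_1$. ∎

## 7. Proof of Theorem B and the Corollary

We use a standard fact about a finite non-abelian simple group $S$. If $N_1,\dots,N_r$ are distinct normal subgroups of $F$ with quotient $S$, then $F/\bigcap N_i\cong S^r$. Moreover, the $N_i$ are the only maximal normal subgroups containing their intersection.

### The listed subgroups are maximal

Type 1 consists of preimages of maximal parabolic subgroups of $\mathrm{SL}_n(\mathbb F_p)$. The actions in type 2 are $2$-transitive.

For type 3, recall that $G_n$ is transitive on the generating $n$-tuples of a finite group $Q$ whenever $n>2t$, where $t=\lfloor\log_2|Q|\rfloor$. Indeed, Lemma 2.1 reduces any such tuple to the form $(\mathbf u,\mathbf 1,\mathbf 1)$, with blocks of lengths $t,t,n-2t$. Nielsen moves then give
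$$(\mathbf u,\mathbf 1,\mathbf 1)\to(\mathbf u,\mathbf v,\mathbf 1)\to(\mathbf 1,\mathbf v,\mathbf 1)\to(\mathbf v,\mathbf 1,\mathbf 1)$$
for any generating $t$-tuple $\mathbf v$. Inverting a trivial entry corrects the determinant.

Taking $Q=S^{2r}$ shows that $G_n$ is $2r$-transitive on $\mathcal Y=\{M\lhd F:F/M\cong S\}$. Fixing a short generating tuple of $S$ and varying the other entries gives $|\mathcal Y|\ge|S|^{n/2}>2r$. So $\mathrm{Sym}(\mathcal Y)$ is primitive on the $r$-subsets of $\mathcal Y$. The group $G_n$ has the same orbits on pairs of $r$-subsets, so it is primitive too. The stabilizers of $r$-subsets are the subgroups of type 3.

### The list is complete

Let $\Gamma<G_n$ be maximal, of index at most $2^{cn^2}$, with $c=10^{-5}$. By $(\mathrm Q_n)$ we have $n>10^4$. Put $k=\lfloor n/1080\rfloor\ge n/2160$. Then $60k^2\ge cn^2+1$, so Theorem C applies to $\Gamma\le\mathrm{Aut}(F)$. Let $N$ be the subgroup it provides. By maximality, it suffices to show that $\Gamma$ lies in a listed subgroup.

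*Case 1: $F/N$ is not perfect.* For some prime $p$, the image of $N$ in $H/pH$ has codimension between $1$ and $2k<n$. It is $\Gamma$-invariant. This is type 1.

*Case 2: $F/N$ is perfect and non-trivial.* Choose a simple quotient $S$ of $F/N$. Intersect all normal subgroups of $F$ that contain $N$ and have quotient $S$. The result is $\Gamma$-invariant, and its quotient $S^r$ has order at most $4^k<2^{n/4}$. This is type 3.

*Case 3: $N=F$.* Then $\Theta_n\le\Gamma$, and in some basis $K_1=F^1$ and $K_2=F^2$. Let $\Delta$ be the image of $\Gamma$ in $\mathrm{SL}(H)$, and let $f_1,\dots,f_n$ be the basis of $H^*$ dual to the $e_i$. For $f\in H^*$ put
$$U_f=\{\xi\mapsto\xi+f(\xi)v\ :\ v\in\ker f\}.$$
The group $\Delta$ contains $U_{f_1}$ and $U_{f_2}$. Hence it contains the copy of $\mathrm{SL}_2(\mathbb Z)$ on $\langle e_1,e_2\rangle$, and $U_f$ for every $f$ in the orbit $\Delta f_1$.

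Suppose this orbit does not span $H^*$. Then its span is proper and non-zero modulo some prime, and the annihilator of that span shows that $\Gamma$ has type 1.

So suppose the orbit spans $H^*$. Consider the additive group
$$\Lambda=\{f\in H^*:f(e_1)=0\text{ and }(\xi\mapsto\xi+f(\xi)e_1)\in\Delta\},$$
which contains $f_2$. Any $f\in\Delta f_1$ can be moved by $\mathrm{SL}_2(\mathbb Z)$ to some $\tilde f\in\Delta f_1$ with $\tilde f(e_1)=0$. Then $\tilde f\in\Lambda$ and $f-\tilde f\in\langle f_1,f_2\rangle$. So $H^*=\mathbb Zf_1+\Lambda$, and $\Lambda$ contains $f_2,\dots,f_n$. Thus $\Delta$ contains all elementary matrices in the first row and the first column. Hence $\Delta=\mathrm{SL}(H)$.

By Lemma 2.2, $\Psi(\Gamma)$ is maximal in $H\rtimes\mathrm{SL}(H)$. Its intersection with $H$ is a proper invariant sublattice of finite index, so equals $dH$ with $d>1$. Maximality forces $d$ to be a prime $p$. Therefore $\Psi(\Gamma)/pH\cong\mathrm{SL}_n(\mathbb Z)$ acts affinely on $\mathbb F_p^n$, with the standard linear part. We show that it has a fixed point.

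Let $E_{ij}$ be the matrix adding coordinate $j$ to coordinate $i$, and let $b_{ij}$ be its translation part. For $l\ne i$, choose $h\notin\{i,j,l\}$. Since $E_{ij}$ commutes with $E_{hl}$,
$$(b_{ij})_l\,e_h=(b_{hl})_j\,e_i,$$
and so $(b_{ij})_l=0$. Thus $E_{ij}$ acts by $\xi_i\mapsto\xi_i+\xi_j+\beta_{ij}$ for some scalar $\beta_{ij}$. The relation $[E_{ih},E_{hj}]=E_{ij}$ gives $\beta_{ij}=\beta_{hj}$. Call this common value $\beta_j$. The point $(-\beta_1,\dots,-\beta_n)$ is fixed, so $\Gamma$ has type 2. ∎

### Proof of the Corollary

Types 1 and 3 are stabilizers of finite-index normal subgroups of $F$, so they are congruence subgroups. For type 2, let $M=\ker(F\to H/pH)$, and let $M^2$ be generated by the squares in $M$. If $\alpha$ acts trivially on $F/M^2$, then $J(\alpha)$ is the identity over $\mathbb F_2[H/pH]$. Hence $\delta(\alpha)\in pH$, and $\alpha$ acts trivially in the affine action.

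Inner automorphisms lie in all subgroups of types 1 and 3. Conjugation by $x_j$ equals $\prod_{i\ne j}\kappa_{ij}$, which acts affinely as translation by $(n-1)e_j$. This gives the statement about $\mathrm{SOut}(F_n)$.

The permutation groups in types 1 and 2 are $\mathrm{PSL}_n(\mathbb F_p)$ and $\mathbb F_p^n\rtimes\mathrm{SL}_n(\mathbb F_p)$. For $n\geq5$ these are not alternating. Type 3 with $r\ge2$ is not $2$-transitive. Only type 3 with $r=1$ remains. ∎

### The exponent $n^2$ is optimal

Take a maximal subgroup of $\mathrm{SL}_n(\mathbb F_2)$ containing the irreducible cyclic subgroup $\mathbb F_{2^n}^\times$. Its preimage in $G_n$ is maximal, of index less than $2^{n^2}$. It is irreducible modulo $2$ and surjects onto $\mathrm{SL}_n(\mathbb F_p)$ for odd $p$, so it is not of type 1.

It also contains $\mathrm{IA}_n$, which no subgroup of type 2 or 3 does. In type 2, $\mathrm{IA}_n$ acts transitively. In type 3, choose a basis with $x_1\in N$; then some $\rho_1([x_i,x_j])$ moves $N$. So Theorem B is false with $c=1$.

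## References

[BCFLS] L. Babai, G. Cooperman, L. Finkelstein, E. Luks, Á. Seress, *Fast Monte Carlo algorithms for permutation groups*, J. Comput. System Sci. 50 (1995).

[BGP] A. J. Berrick, V. Gebhardt, L. Paris, *Finite index subgroups of mapping class groups*, arXiv:1105.2468.

[BKP] B. Baumeister, D. Kielak, E. Pierro, *On the smallest non-abelian quotient of $\mathrm{Aut}(F_n)$*, Proc. London Math. Soc. 118 (2019), 1547–1591.

[Gi] R. Gilman, *Finite quotients of the automorphism group of a free group*, Canad. J. Math. 29 (1977).

[K1] S. Kolay, *Smallest non-cyclic quotients of braid and mapping class groups*, arXiv:2110.02162.

[K2] S. Kolay, *Smallest non-cyclic quotients of the automorphism group of free groups*, arXiv:2110.01779.

[KL] P. Kleidman, M. Liebeck, *The Subgroup Structure of the Finite Classical Groups*, Cambridge University Press, 1990.

[Ma] W. Magnus, *Über $n$-dimensionale Gittertransformationen*, Acta Math. 64 (1935).

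[Me] J. Mennicke, *Finite factor groups of the unimodular group*, Ann. of Math. 81 (1965).

[Sa] T. Satoh, *First cohomology groups of the automorphism group of a free group with coefficients in the abelianization of the IA-automorphism group*, arXiv:0901.0589.

[Sp] R. Spector, *On the smallest non-trivial action of $\mathrm{SAut}(F_n)$ for small $n$*, arXiv:2108.13152.
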